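\documentclass[letterpaper,reqno]{amsart}
\usepackage{mathtools,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}

\newcommand\Dm{\mathbb{D}}
\newcommand\Tm{\mathbb{T}}
\newcommand\Cm{\mathbb{C}}
\newcommand\A{\mathcal{A}}
\newcommand\E{\mathcal{E}}
\newcommand\Sc{\mathcal{S}}
\newcommand\inward{{\partial_+SM}}
\newcommand\dbar{\overline{\partial}}
\newcommand\eps{\varepsilon}
\renewcommand\d{\mathrm{d}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Id{\operatorname{Id}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\calclayout

\title[A Szeg\H{o} theorem for tensor tomography and boundary rigidity]{A Szeg\H{o} Theorem for X-ray Tensor Tomography\\ and Boundary Rigidity}
\author{Claude}
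\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a simple Riemannian surface, we show that the fan-beam data of an integrable tensor field either vanish identically, or have a size whose logarithm is integrable in the position of the source. This identifies the sets of sources that suffice for tensor tomography: a closed subset of the boundary determines tensors modulo potentials, for all simple metrics, all orders and all boundary weights $d^\gamma$, $\gamma>-1$, if and only if it is not a Beurling--Carleson set. The same logarithmic law holds for the difference of two boundary distance functions. In particular, given the induced metric on the boundary, a simple surface is determined by the travel times from one slowly convergent sequence of sources. No analyticity is assumed.
\end{abstract}
\maketitle

\section{Introduction}

We consider the geodesic X-ray transform of a symmetric $m$-tensor $f$ on a simple surface $(M,g)$,
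\begin{equation}
I_mf(x,\alpha)=\int_0^{\tau(x,\alpha)} f\big(\dot\gamma_{x,\alpha}(t),\dots,\dot\gamma_{x,\alpha}(t)\big)\,\d t .
\label{eq:Im}
\end{equation}
Here $\gamma_{x,\alpha}$ is the unit speed geodesic leaving the \emph{source} $x\in\partial M$ at an angle $\alpha$ from the normal, and $\tau(x,\alpha)$ is its length. We call $I_mf(x,\cdot)$ the \emph{fan} at $x$. The tensor may be supported up to the boundary and may be singular there. For $m=2$, \eqref{eq:Im} linearizes the problem of finding a metric from the travel times between boundary points. We ask which sets of sources are enough, in the linear problem and in the nonlinear one.

When all fans are measured, both problems are well understood. Pestov and Uhlmann proved that simple surfaces are boundary rigid \cite{PU05}, and Paternain, Salo and Uhlmann found the kernel of $I_m$ for all $m$ \cite{PSU13}. On the Euclidean disk, Kay and Monard \cite{KM}, building on \cite{MMZ}, describe the kernel, range and inversion of the transforms $I_md^\gamma$, where $d$ is a boundary defining function. The range has infinite codimension, so that full data are redundant.

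Partial data are harder. In the Euclidean plane, a function is determined by \emph{any} infinite set of fans whose sources stay away from the convex hull of its support \cite{HSSW}; see \cite{SSW} for parallel beams. This rests on analyticity, as does the support theorem of \cite{KS}. For smooth metrics, local results were first obtained in dimensions three and higher \cite{UV,SUV}. Surfaces were treated very recently. The preprint \cite{Two} proves local injectivity modulo potentials near a strictly convex boundary point, as well as solenoidal injectivity on nontrapping surfaces with strictly convex boundary and on all simple manifolds. The preprint \cite{Lens} treats local and global lens rigidity and tensor tomography on surfaces. To our knowledge, all uniqueness theorems for general smooth surfaces use an open set of geodesics.

We show that far fewer geodesics are needed, and we find the exact threshold. The model is Szeg\H{o}'s theorem that $\log|\phi|$ is integrable on the circle for every nonzero $\phi$ in the Hardy space. The fans of a tensor obey the same law (Theorem~\ref{thm:szego}), although the metric is only smooth. The resulting condition on the set of sources is necessary and sufficient (Theorem~\ref{thm:sources}), and some countable sets satisfy it. The same sets suffice for boundary rigidity (Theorem~\ref{thm:rigidity}) and for the non-Abelian X-ray transform (Theorem~\ref{thm:nonabelian}).

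The next section contains the precise statements, followed by a plan of the proofs.

\section{Statement of main results}

\subsection{Preliminaries and notation}

A smooth compact connected surface $(M,g)$ is \emph{simple} if it is nontrapping, has strictly convex boundary and has no conjugate points. It is then a disk, which we orient. We refer to \cite{PSU23} for the standard facts on such surfaces. Let $X$ generate the geodesic flow $\varphi_t$ on the unit tangent bundle $SM$, and let $\d\Sigma^3$ be the Liouville measure.

Points of $\partial SM$ are written $(x,\alpha)$, where $\alpha$ is the oriented angle from the inward normal, and $\inward=\{|\alpha|\le\pi/2\}$. We set $\mu=\cos\alpha$ and denote arclength on $\partial M$ by $\d s$. On $\inward$ we have the scattering relation $\Sc=\varphi_\tau$ and the reversal of geodesics $\Sc_A=-\Sc\colon\inward\to\inward$. Both preserve $|\mu|\,\d\alpha\,\d s$. We measure the fan at $x$ of a function $k\in L^1(\inward,\mu\,\d\alpha\,\d s)$ by
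\[
\|k\|_x:=\int_{-\pi/2}^{\pi/2}|k(x,\alpha)|\,\mu\,\d\alpha .
\]

A symmetric $m$-tensor $f$, possibly complex, is identified with the function $\ell_mf(z,v)=f_z(v,\dots,v)$ on $SM$. By Santal\'o's formula, $I_m$ maps $L^1(M;S^m(T^*M))$ to $L^1(\inward,\mu\,\d\alpha\,\d s)$. We call an integrable $m$-tensor $f$ \emph{potential} if there is an integrable $(m-1)$-tensor $q$ such that
\begin{equation}
\int_{SM}(\ell_mf)\,h\,\d\Sigma^3=-\int_{SM}(\ell_{m-1}q)\,Xh\,\d\Sigma^3,\qquad h\in C^\infty(SM).
\label{eq:potential}
\end{equation}
For $m=0$ this means $f=0$. Equation \eqref{eq:potential} is the weak form of $f=\d^sq$, $q|_{\partial M}=0$, where $\d^s$ is the symmetrized covariant derivative. It implies $I_mf=0$. If $f$ is smooth, then $q$ can be taken smooth \cite{PSU13}.

\subsection{Logarithmic integrability}

\begin{theorem}[Szeg\H{o} theorem for the X-ray transform]\label{thm:szego}
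Let $(M,g)$ be a simple surface, $m\ge0$ and $f\in L^1(M;S^m(T^*M))$. If $f$ is not potential, then
\[
\int_{\partial M}\log\|I_mf\|_x\,\d s(x)>-\infty .
\]
\end{theorem}

Thus the fans from any set of positive measure determine $f$ modulo potentials. The theorem covers the weighted spaces of \cite{KM}, since $d^\gamma L^2(M,d^\gamma\,\d\mathrm{vol})\subset L^1(M)$ for $\gamma>-1$.

\subsection{Characterization of the sets of sources}

Let $\Dm$ be the closed unit disk and $\Tm=\partial\Dm$.

\begin{definition}
A nonempty closed set $E\subset\partial M$ is a \emph{Beurling--Carleson set} \cite{Beu,Car} if
\[
\int_{\partial M}\log\dist(x,E)\,\d s(x)>-\infty .
\]
Equivalently, $E$ has measure zero and the lengths $l_j$ of its complementary arcs satisfy $\sum_jl_j\log(1/l_j)<\infty$.
\end{definition}

This notion does not depend on the metric.

\begin{theorem}[Sets of sources]\label{thm:sources}
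For a nonempty closed set $E\subset\Tm$, the following are equivalent.

(a) $E$ is not a Beurling--Carleson set.

(b) For every simple metric on $\Dm$, every $m\ge0$ and $\gamma>-1$, and every H\"older continuous symmetric $m$-tensor $f$, the condition $I_md^\gamma f(x,\cdot)=0$ for all $x\in E$ implies that $d^\gamma f$ is potential.

(c) The implication in (b) holds for the Euclidean metric, $\gamma=0$, one value of $m$, and all smooth $f$.
\end{theorem}

For example, the sources $e^{i/\log j}$, $j\ge2$, suffice on every simple surface. The sources $e^{i/(\log j)^2}$ do not suffice even on the Euclidean disk.

\subsection{Boundary rigidity and the non-Abelian transform}

Let $r_g$ denote the distance function of $g$.

\begin{theorem}[Boundary rigidity from thin sets of sources]\label{thm:rigidity}
Let $g_1,g_2$ be simple metrics on $M$ which induce the same metric on $\partial M$, and set
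\[
\delta(x):=\max_{y\in\partial M}|r_{g_1}(x,y)-r_{g_2}(x,y)|,\qquad x\in\partial M.
\]
If $\int_{\partial M}\log\delta\,\d s=-\infty$, then $g_2=\Psi^*g_1$ for a diffeomorphism $\Psi$ of $M$ with $\Psi|_{\partial M}=\Id$. In particular, this holds if $r_{g_1}=r_{g_2}$ on $E\times\partial M$ for a nonempty closed set $E$ which is not a Beurling--Carleson set.
\end{theorem}

Next, let $A$ be a smooth one-form and $\Phi$ a smooth function on $M$, both with values in $\Cm^{n\times n}$. Their non-Abelian X-ray transform is $C_{A,\Phi}:=U|_{\inward}$, where $XU+(\ell_1A+\Phi)U=0$ on $SM$ and $U\circ\Sc=\Id$.

\begin{theorem}\label{thm:nonabelian}
Let $(M,g)$ be simple, and let $E\subset\partial M$ be a nonempty closed set which is not a Beurling--Carleson set. Suppose that $C_{A_1,\Phi_1}=C_{A_2,\Phi_2}$ on all geodesics which start or end in $E$. Then there is $G\in C^\infty(M;GL(n,\Cm))$ with $G|_{\partial M}=\Id$ such that $A_2=G^{-1}\d G+G^{-1}A_1G$ and $\Phi_2=G^{-1}\Phi_1G$.
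\end{theorem}

All four theorems are two-dimensional. We do not know whether the threshold is sharp in Theorem~\ref{thm:rigidity}, nor whether the Euclidean metric in Theorem~\ref{thm:sources}(c) can be replaced by any given simple metric.

\subsection{Data of holomorphic type}

The results above come from a single statement about the data space. By a \emph{first integral} we mean a function $w\in C^\infty(SM)$ with $Xw=0$. We write $w=\sum_jw_j$ for the Fourier series of $w$ along the fibers of $SM$.

\begin{definition}
A function $k\in L^1(\inward,\mu\,\d\alpha\,\d s)$ is \emph{of holomorphic type} if, for some integer $j_0$,
\[
\int_{\inward}k\,w\,\mu\,\d\alpha\,\d s=0\quad\text{for every first integral $w$ with $w_j=0$ for all $j<j_0$.}
\]
\end{definition}

\begin{theorem}\label{thm:main}
Let $(M,g)$ be simple and let $k\ne0$ be of holomorphic type. Then
\[
\int_{\partial M}\log\big(\|k\|_x+\|k\circ\Sc_A\|_x\big)\,\d s(x)>-\infty .
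\]
\end{theorem}

The proof uses the algebra of fiberwise holomorphic first integrals. These go back to \cite{PU05,SU11,PSU13}, and they are the holomorphic functions on the transport twistor space of \cite{BP}. Suitably chosen first integrals also underlie the linear and nonlinear arguments of \cite{Lens}. We show that this algebra contains close approximations to the outer functions and Blaschke factors of the source variable. If the logarithmic integral diverges, the outer functions show that $k$ also annihilates first integrals with a pole. We then move this pole, as in the proof of Runge's theorem, to an arbitrary point of the boundary, where it isolates one fan.

\medskip
\noindent{\bf Outline.} Section~\ref{sec:first} sets up the algebra and proves an approximation result for it. Section~\ref{sec:main} proves Theorem~\ref{thm:main}. Theorems~\ref{thm:szego} and~\ref{thm:sources} are derived in Section~\ref{sec:linear}, and Theorems~\ref{thm:rigidity} and~\ref{thm:nonabelian} in Section~\ref{sec:nonlinear}. Appendix~\ref{sec:weights} records the regularity of singularly weighted data.

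\section{Holomorphic first integrals}\label{sec:first}

\subsection{Fiberwise Fourier analysis}

We use global isothermal coordinates, so that $M=\Dm$ and $g=e^{2\lambda}|\d z|^2$. Let $\partial,\dbar$ be the Wirtinger derivatives, and let $\theta$ be the Euclidean argument of a unit vector. The mode $w_j$ is a function of $z$ times $e^{ij\theta}$. We have $X=\eta_++\eta_-$, where $\eta_\pm$ shifts modes by $\pm1$, and
\[
\eta_-\phi=e^{-\lambda}e^{-i\theta}\,\dbar\phi=\ell_1(\dbar\phi\,\d\bar z),\qquad\phi\in C^\infty(\Dm).
\]
Write $w^+=\sum_{j\ge0}w_j$ and $w^-=w-w^+$. Let $\E$ be the Fr\'echet space of first integrals with only even modes, and set
\[
\A:=\{w\in\E\;|\;w^-=0\}.
\]
This is an algebra which contains the constants and is stable under $w\mapsto e^w$. Separating modes in $Xw=0$ gives
\begin{equation}
Xw^+=\eta_-w_0=-Xw^-,\qquad w\in\E .
\label{eq:split}
\end{equation}

We use two results of Pestov and Uhlmann \cite{PU05} on simple surfaces; see also \cite{PSU23}.
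\begin{itemize}
\item[(PU1)] If $h\in C^\infty(\partial SM)$ satisfies $h=h\circ\Sc$ on $\inward$, then $h$ is the trace of a unique first integral.
\item[(PU2)] Every function in $C^\infty(M)$ equals $w_0$ for some first integral $w$.
\end{itemize}
The even part of a first integral is a first integral, and $\dbar$ maps $C^\infty(\Dm)$ onto itself. Hence (PU2) shows that
\begin{equation}
\E\ni w\longmapsto\dbar w_0\in C^\infty(\Dm)\quad\text{is surjective.}
\label{eq:onto}
\end{equation}
The next lemma is the existence of holomorphic integrating factors \cite{SU11,PSU13,BP}. We recall its short proof.

\begin{lemma}\label{lem:hif}
(1) If $\psi\in C^\infty(SM)$ has only odd modes $j\ge-1$, then $\psi=Xh$ for some $h\in C^\infty(SM)$ with only even modes $j\ge0$.

(2) There is a first integral $\varpi=e^{i\theta+h}$, where $h$ has only even modes $j\ge0$.
\end{lemma}

\begin{proof}
(1) Integrating along the geodesics of a slightly larger simple surface gives a smooth solution of $Xu=\psi$, and we may replace $u$ by its even part. Then $Xu^+=\psi-\eta_+u_{-2}$. By \eqref{eq:onto} there is $w\in\E$ with $\eta_-w_0=\eta_+u_{-2}$. By \eqref{eq:split}, $h=u^++w^+$ is a solution.

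(2) Apply (1) to $\psi=-iX\theta$, which has only the modes $\pm1$.
\end{proof}

\subsection{Endpoint coordinates}

For $z\ne\zeta$ in $\Dm$, let $\theta(z,\zeta)$ be the argument of the initial velocity of the geodesic from $z$ to $\zeta$. The letters $x,y$ denote points of $\Tm\subset\Cm$, and $\d x,\d y$ denote normalized Lebesgue measure on $\Tm$.

\begin{lemma}\label{lem:chords}
There is a real function $\sigma\in C^\infty(\Dm\times\Dm)$ such that
\begin{equation}
\theta(z,\zeta)=\arg(\zeta-z)+\sigma(z,\zeta).
\label{eq:angle}
\end{equation}
The function $\Theta(x,y):=e^{2i\theta(x,y)}=-xy\,e^{2i\sigma(x,y)}$ is smooth on $\Tm^2$, and
\[
\vartheta(x,y):=\partial_t\arg\Theta(x,ye^{it})|_{t=0}>0\quad\text{on }\Tm^2 .
\]
In particular, each $\Theta(x,\cdot)$ is a diffeomorphism of $\Tm$.
\end{lemma}

\begin{proof}
The geodesic $\gamma\colon[0,1]\to\Dm$ from $z$ to $\zeta$ depends smoothly on $(z,\zeta)$ and solves $\ddot\gamma+2\partial\lambda(\gamma)\dot\gamma^2=0$. Integrating twice,
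\[
\zeta-z=\dot\gamma(0)\,b(z,\zeta),\qquad b(z,\zeta):=\int_0^1\exp\Big(-2\int_0^t\partial\lambda(\gamma)\dot\gamma\Big)\,\d t .
\]
The smooth function $b$ equals $1$ on the diagonal, and the identity shows that it has no zeros elsewhere. So \eqref{eq:angle} holds with $\sigma=-\arg b$. The formula for $\Theta$ follows from $(y-x)/(\bar y-\bar x)=-xy$.

Off the diagonal, $\vartheta\ne0$, because there are no conjugate points and geodesics meet the boundary transversally. Near the diagonal, $\sigma=\Im\big(\partial\lambda(z)(\zeta-z)\big)+O(|\zeta-z|^2)$. This gives $\vartheta(x,x)=1+\partial_r\lambda(x)$, which is $e^\lambda$ times the geodesic curvature of the boundary. Hence $\vartheta>0$ everywhere. Finally, $\Theta(x,\cdot)$ has degree one.
\end{proof}

Through $e^{2i\theta}=\Theta(x,y)$, we identify smooth even functions on $\partial SM$ with $C^\infty(\Tm^2)$. The scattering relation becomes the exchange of $x$ and $y$. By (PU1) and the open mapping theorem, taking traces is an isomorphism of Fr\'echet spaces
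\begin{equation}
\E\cong\{w\in C^\infty(\Tm^2)\;|\;w(x,y)=w(y,x)\}.
\label{eq:iso}
\end{equation}
We use this identification from now on, and $C^k$ norms of elements of $\E$ are taken on $\Tm^2$ unless stated otherwise. Any $c\in C^\infty(\Tm^2)$ has an expansion $c=\sum_{j}c^{(j)}(x)\Theta^j$. We define its \emph{defect} by
\[
Dc:=\sum_{j<0}c^{(j)}(x)\,\Theta^j .
\]
The operator $D$ is continuous on $C^\infty(\Tm^2)$ and commutes with multiplication by functions of $x$. For $w\in\E$, $Dw$ is the trace of $w^-$. For $w\in\A$, the function $w(x,\cdot)$ extends holomorphically to the disk in the variable $\Theta$. We denote this extension by $\widehat w(x,\cdot)$.

\subsection{Approximation by holomorphic first integrals}

A symmetric function with small defect is close to $\A$. The integral equation \eqref{eq:fredholm} in the proof is a variant of the Fredholm equations of \cite{PU04}.

\begin{proposition}\label{prop:approx}
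For every $k\ge0$ there are $s$ and $C$ such that, for each $w\in\E$, some $w'\in\A$ satisfies
\[
\|w-w'\|_{C^k}\le C\|Dw\|_{C^s}.
\]
\end{proposition}

\begin{proof}
Put $e=Dw$ and $\phi=\dbar w_0$. We first show that for every $l$ there are $s$ and $C$ with
\begin{equation}
\|\phi\|_{C^l(\Dm)}\le C\|e\|_{C^s}.
\label{eq:interior}
\end{equation}
Let $v\in\E$ be the function $e(x,y)+e(y,x)$. By \eqref{eq:iso}, each norm $\|v\|_{C^l(SM)}$ is bounded by a $C^s$ norm of $e$. By \eqref{eq:split}, if $\gamma$ is the geodesic from $(z,\theta)$ to the boundary, of length $\tau$, then
\begin{equation}
w^-(z,\theta)=w^-\big(\varphi_\tau(z,\theta)\big)+\int_\gamma\phi\,\d\bar\zeta .
\label{eq:transport}
\end{equation}
In particular, $|I_1(\phi\,\d\bar z)|\le2\|e\|_{C^0}$.

Now integrate \eqref{eq:transport} over $\theta\in[0,2\pi]$ at an interior point $z$. The left side gives $0$, and the first term on the right gives $\pi v_0(z)$. In geodesic polar coordinates, the last term gives $\int_\Dm\phi\,\d\bar\zeta\wedge\d_\zeta\theta(z,\zeta)$. With \eqref{eq:angle} and the Euclidean area element $\d A$, we get
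\[
\pi v_0(z)+\int_\Dm\Big(\frac1{\zeta-z}+2i\,\partial_\zeta\sigma(z,\zeta)\Big)\phi(\zeta)\,\d A(\zeta)=0 .
\]
Applying $\dbar$ in $z$ yields
\begin{equation}
\phi=\dbar v_0+\mathcal W\phi,\qquad \mathcal W\phi(z):=\frac{2i}\pi\int_\Dm\dbar_z\partial_\zeta\sigma(z,\zeta)\,\phi(\zeta)\,\d A(\zeta).
\label{eq:fredholm}
\end{equation}
The kernel of $\mathcal W$ is smooth on $\Dm\times\Dm$. So \eqref{eq:interior} follows once we know that
\[
\|\phi\|_{C^0}\le C\big(\|v\|_{C^1(SM)}+\|e\|_{C^0}\big).
\]
If this failed, there would be a sequence along which $\|\phi\|_{C^0}=1$ while the bracket tends to $0$. By \eqref{eq:fredholm} and the compactness of $\mathcal W$, a subsequence would converge uniformly to some $\phi\ne0$ with $\phi=\mathcal W\phi$ and $I_1(\phi\,\d\bar z)=0$. This $\phi$ is smooth, and solenoidal injectivity for one-forms \cite{AR} gives $\phi\,\d\bar z=\d p$ with $p|_\Tm=0$. Then $p$ is antiholomorphic and vanishes on $\Tm$, so $\phi=0$. This contradiction proves \eqref{eq:interior}.

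By \eqref{eq:onto}, the open mapping theorem and \eqref{eq:interior}, there is $u\in\E$ with $\dbar u_0=\phi$ and
\[
\|u\|_{C^k}+\|Du\|_{C^k}\le C\|e\|_{C^s}
\]
for some $s\ge k$ independent of $w$. By \eqref{eq:split}, $w':=(w-u)^+$ is a first integral, so $w'\in\A$. On $\Tm^2$ we have $w-w'=u+e-Du$, which proves the estimate.
\end{proof}

Holomorphic functions of an endpoint have a smooth defect, controlled by very weak norms. Let $A^\infty$ be the space of functions $\phi=\sum_{n\ge0}\phi_nz^n$ which are smooth on $\Dm$ and holomorphic inside. For $J\ge0$, set
\[
\|\phi\|_{-J}:=\sup_{n\ge0}\,(1+n)^{-J}|\phi_n| .
\]

\begin{lemma}\label{lem:smoothing}
For all integers $s,J\ge0$ there are $s'$ and $C$ such that
\[
\big\|D[c(x,y)\phi(y)]\big\|_{C^s}\le C\|c\|_{C^{s'}}\|\phi\|_{-J},\qquad c\in C^\infty(\Tm^2),\ \phi\in A^\infty .
\]
\end{lemma}

\begin{proof}
For $n\ge0$ and $j\ge1$, the coefficient of $\Theta^{-j}$ in $c\,y^n$ is $\int_\Tm c\,y^n\,\Theta^j\,\vartheta\,\d y$. The phase of $y^n\Theta^j$ has derivative $n+j\vartheta$, which is comparable to $n+j$. After $r$ integrations by parts, the $C^s$ norm in $x$ of this coefficient is at most $C\|c\|_{C^{s+r}}(n+j)^{s-r}$. Also $\|\Theta^{-j}\|_{C^s}\le Cj^s$. Take $r=2s+J+3$, multiply by $|\phi_n|$, and sum over $n$ and $j$.
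\end{proof}

Since $D[\phi(x)+\phi(y)]=D[\phi(y)]$, the last two results combine as follows. Given $k$ and $J$, for each $\phi\in A^\infty$ there is $w\in\A$ with
\begin{equation}
\|w-\phi(x)-\phi(y)\|_{C^k}\le C_{k,J}\|\phi\|_{-J}.
\label{eq:lift}
\end{equation}

\begin{lemma}\label{lem:separate}
If $w(x,y)=w(x',y')$ for all $w\in\A$, then $\{x,y\}=\{x',y'\}$.
\end{lemma}

\begin{proof}
Taking $\phi=z^n$ and $J=1$ in \eqref{eq:lift} gives $x^n+y^n-x'^n-y'^n\to0$ as $n\to\infty$. Multiply by $\bar p^{\,n}$, where $p\in\Tm$, and take Ces\`aro means. It follows that $p$ occurs equally often in the two pairs.
\end{proof}

\section{Logarithmic integrability - Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Reduction to the torus}

Theorem~\ref{thm:main} follows from the next statement.

\begin{proposition}\label{prop:torus}
Let $K\in L^1(\Tm^2)$ be symmetric, with $\iint Kw\,\d x\,\d y=0$ for all $w\in\A$. Set $W(x):=\int_\Tm|K(x,y)|\,\d y$. If $\int_\Tm\log W\,\d x=-\infty$, then $K=0$.
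\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the logarithmic integral is $-\infty$, and let $k_\pm=\frac12(k\pm k\circ\Sc_A)$. Fix a sign and choose $j\ge j_0$ with $(-1)^j=\pm1$. Since $\varpi$ is odd, $k_\pm\varpi^j$ is invariant under $\Sc_A$, while $k_\mp\varpi^j$ changes sign. For $w\in\A$, the first integral $\varpi^jw$ has no modes below $j$. Therefore
\[
\int_\inward k_\pm\varpi^jw\,\mu\,\d\alpha\,\d s=\int_\inward k\,\varpi^jw\,\mu\,\d\alpha\,\d s=0 .
\]
Parametrize geodesics by their endpoints, and define $K$ by $k_\pm\varpi^j\mu\,\d\alpha\,\d s=K\,\d x\,\d y$. Then $K$ is symmetric and annihilates $\A$, and $W(x)\le C(\|k\|_x+\|k\circ\Sc_A\|_x)$. Proposition~\ref{prop:torus} gives $K=0$. As $\varpi$ has no zeros, $k_+=k_-=0$.
\end{proof}

For the rest of this section, $K$ satisfies all the hypotheses of Proposition~\ref{prop:torus}. We write $\langle K,w\rangle=\iint Kw\,\d x\,\d y$.

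\subsection{Approximate Blaschke factors}

Fix an integer $s$ for which Proposition~\ref{prop:approx} holds with $k=1$, and put $J=s+2$. We use the Weierstrass elementary factor
\[
\mathbf e(t):=(1-t)\exp\Big(\sum_{j=1}^{J-1}\frac{t^j}j\Big)=1+O(t^J).
\]
For $\frac12\le|a|<1$, write $\eps=1-|a|^2$ and define three elements of $A^\infty$ by
\[
t_a(z):=\frac{\eps}{1-\bar az},\qquad B_a:=\mathbf e(t_a),\qquad T_a:=\eps^{-1}t_a^J .
\]
We have $|t_a|\le2$ on $\Dm$. Moreover $1-t_a=\bar a(a-z)/(1-\bar az)$ has modulus $|a|$ on $\Tm$. So $B_a$ has one simple zero, at $a$, and $b_0\le|B_a|\le C$ on $\Tm$, with $b_0\in(0,1]$ and $C$ independent of $a$. Direct differentiation, and Cauchy's estimates together with $|t_a(z)|\le\eps/(1-|z|)$, give
\begin{equation}
\|B_a\|_{C^s}+\eps\|T_a\|_{C^s}\le C\eps^{-s},\qquad\|B_a-1\|_{-J}+\eps\|T_a\|_{-J}\le C\eps^J .
\label{eq:factors}
\end{equation}
By Lemma~\ref{lem:smoothing}, the defect $D[B_a(x)B_a(y)]=B_a(x)D[B_a(y)-1]$ is $O(\eps^2)$ in $C^s$. By Proposition~\ref{prop:approx}, we can choose $Q_a\in\A$ with
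\begin{equation}
\|Q_a-B_a(x)B_a(y)\|_{C^1}\le C\eps^2 .
\label{eq:Qa}
\end{equation}
Put $b_1=b_0^2/5$. We restrict $a$ to an annulus $\mathcal U=\{0<\eps<\eps_0\}$ on which the right side of \eqref{eq:Qa} is at most $b_1$. Then $|Q_a|\ge4b_1$ on $\Tm^2$.

Let $a\in\mathcal U$ and $Q=Q_a-\beta$, where $\beta\in\Cm$ and $|\beta|\le b_1$. Then
\begin{equation}
|Q-B_a(x)B_a(y)|\le2b_1,\qquad|Q|\ge3b_1 .
\label{eq:Q}
\end{equation}
So $Q(x,\cdot)$ has winding number one, like $B_a$. Hence $\widehat Q(x,\cdot)$ has exactly one zero $q(x)$ in the open disk. It is simple and depends smoothly on $x$. The Poisson kernel at this zero is the smooth function
\[
P(x,y):=\frac{1-|q(x)|^2}{|\Theta(x,y)-q(x)|^2}\,\vartheta(x,y),
\]
and $\int_\Tm wP\,\d y=\widehat w(x,q(x))$ for $w\in\A$.

\begin{lemma}\label{lem:poisson}
There is $c_*>0$, independent of $a$ and $\beta$, such that $P(x,y)\ge c_*/\eps$ whenever $x\in\Tm$ and $\big|y-a/|a|\big|\le\eps$.
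\end{lemma}

\begin{proof}
By \eqref{eq:Qa}, the derivative of $\widehat Q(x,\cdot)$ is $O(1/\eps)$ on the circle, hence on the disk. With \eqref{eq:Q}, this gives $1-|q(x)|\ge c\eps$.

Since $\int QP\,\d y=0$ and $\int P\,\d y=1$, \eqref{eq:Q} also gives $|\int B_a(y)P\,\d y|\le2b_1/b_0\le\frac12$. Thus
\[
\int_\Tm|B_a(y)-1|\,P(x,y)\,\d y\ge\tfrac12 .
\]
Now $|B_a-1|\le C|t_a|$ is uniformly bounded. It is at most $\frac14$ outside the arc $\big|y-a/|a|\big|\le R\eps$, for a fixed large $R\ge1$. So the integral of $P(x,\cdot)$ over this arc is bounded below by a positive constant. On the arc, $\Theta(x,\cdot)$ varies by $O(\eps)$, while $|\Theta-q|\ge c\eps$. Any two values of $P(x,\cdot)$ there are therefore comparable, and the lemma follows.
\end{proof}

\subsection{Creating a pole}

Call $a\in\mathcal U$ \emph{removable} if
\[
\langle K,wQ_a^{-j}\rangle=0\qquad\text{for all }w\in\A\text{ and }j\ge1 .
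\]

\begin{lemma}\label{lem:one}
Some point of $\mathcal U$ is removable.
\end{lemma}

\begin{proof}
\emph{Step 1: choice of the point.} Let $k_0$ be the integer $s'$ given by Lemma~\ref{lem:smoothing} for our $s$ and the norm $\|\cdot\|_{-0}$. Let $C_0=2C_{k_0,0}$, with the constant from \eqref{eq:lift}. These numbers depend only on $g$. Fix $\eps<\eps_0$ so small that
\[
c_*/\eps\ge2C_0+1 .
\]
By compactness, there is $x_*\in\Tm$ such that $\log^+(1/W)$ is not integrable on any arc centered at $x_*$. Take $a=\sqrt{1-\eps}\,x_*$. Fix $w\in\A$ and $|\beta|\le b_1$, and let $Q$, $q$ and $P$ be as above. We will show that $\langle K,w/Q\rangle=0$. Differentiating in $\beta$ at $0$ then proves the lemma. Below, $C'$ denotes constants which may depend on $K$, $a$, $\beta$ and $w$, but not on the function $\psi$ of Step 2.

\emph{Step 2: an outer function.} Let $\Gamma=\{y\in\Tm\;|\;|y-x_*|<\eps\}$. The functions $\psi=1_\Gamma\min\big(n,\frac12\log^+(1/W)\big)$ satisfy $We^{2\psi}\le W+1$, and their integrals tend to infinity with $n$. We approximate each of them boundedly and almost everywhere. This gives smooth functions $\psi\ge0$ supported in $\Gamma$ such that
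\[
\int_\Tm We^{2\psi}\,\d x\le\|W\|_{L^1}+2,\qquad N:=\int_\Tm\psi\,\d x\ \text{ is arbitrarily large.}
\]
Let $H\in A^\infty$ have real part $\psi$ on $\Tm$, with $H(0)=N$. Then $\|H\|_{-0}\le2N$. Also $|e^{-H}|\le1$, so $\|e^{-H}\|_{-0}\le1$. By \eqref{eq:lift}, there is $G\in\A$ with
\[
G=H(x)+H(y)+v,\qquad\|v\|_{C^{k_0}}\le C_0N .
\]
The inequality $2e^{\psi(x)+\psi(y)}\le e^{2\psi(x)}+e^{2\psi(y)}$ and the symmetry of $K$ give
\begin{equation}
\|Ke^G\|_{L^1}\le C'e^{C_0N}.
\label{eq:loss}
\end{equation}
On the other hand, $G$ is large at the zeros of $\widehat Q$. Indeed,
\[
\widehat G(x,q(x))=H(x)+\Lambda(x),\qquad\Lambda(x):=\int_\Tm\big(H(y)+v(x,y)\big)P(x,y)\,\d y .
\]
By Lemma~\ref{lem:poisson}, and since $P$ is smooth and $\|H\|_{-0}\le2N$,
\begin{equation}
\Re\Lambda\ge(c_*/\eps-C_0)N\ge(C_0+1)N,\qquad\|\Lambda\|_{C^{k_0}}\le C'N .
\label{eq:gain}
\end{equation}

\emph{Step 3: division.} Consider $\chi:=we^{-G}/Q\in\E$. For fixed $x$, it extends meromorphically in the variable $\Theta$, with at most a simple pole at $q(x)$. Its defect is the principal part at that pole:
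\[
D\chi=e^{-H(x)}c(x,y),\qquad c(x,y):=\frac{\rho(x)\,e^{-\Lambda(x)}}{\Theta(x,y)-q(x)} .
\]
Here $\rho(x)$ is the residue of $\widehat w/\widehat Q$, which is smooth and independent of $\psi$. By \eqref{eq:gain}, for $N\ge1$,
\[
\|c\|_{C^{k_0}}\le C'N^{k_0}e^{-(C_0+1)N}.
\]
We have no control on the derivatives of $e^{-H}$, so we first subtract
\[
p(x,y):=e^{-H(x)}c(x,y)+e^{-H(y)}c(y,x)\in\E,\qquad\|p\|_{C^0}\le2\|c\|_{C^0}.
\]
Since $Dc=c$, we have $D(\chi-p)=-D[c(y,x)e^{-H(y)}]$. By Lemma~\ref{lem:smoothing}, its $C^s$ norm is at most $C\|c\|_{C^{k_0}}$. Proposition~\ref{prop:approx}, applied to $\chi-p$, now yields $w'\in\A$ with
\[
\|\chi-w'\|_{C^0}\le C'N^{k_0}e^{-(C_0+1)N}.
\]
As $e^Gw'\in\A$ is annihilated by $K$, \eqref{eq:loss} gives
\[
|\langle K,w/Q\rangle|=|\langle Ke^G,\chi-w'\rangle|\le C'N^{k_0}e^{-N}.
\]
Letting $N\to\infty$ completes the proof.
\end{proof}

\subsection{Moving the pole to the boundary}

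\begin{lemma}\label{lem:all}
Every point of $\mathcal U$ is removable.
\end{lemma}

\begin{proof}
If $a'$ is close enough to $a$, then \eqref{eq:Qa} gives $|Q_a-Q_{a'}|\le3b_1$. Since $|Q_a|\ge4b_1$, the series
\[
Q_{a'}^{-j}=\sum_{n\ge0}\binom{n+j-1}{n}(Q_a-Q_{a'})^n\,Q_a^{-n-j}
\]
converges uniformly on $\Tm^2$. So $a'$ is removable if $a$ is. The same holds with $a$ and $a'$ exchanged. The set of removable points is thus open and closed in the connected set $\mathcal U$, and it is nonempty by Lemma~\ref{lem:one}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:torus}]
Fix $j\ge0$ and let $c=\Theta^j$, so that $Dc=0$. Consider
\[
p_a:=T_a(x)B_a(y)c(x,y)+T_a(y)B_a(x)c(y,x)\in\E .
\]
Then $\|p_a\|_{C^0}=O(1/\eps)$. By Lemma~\ref{lem:smoothing} and \eqref{eq:factors},
\[
Dp_a=T_a(x)\,D\big[(B_a(y)-1)c(x,y)\big]+B_a(x)\,D\big[T_a(y)c(y,x)\big]
\]
is $O(\eps^{J-s-1})=O(\eps)$ in $C^s$. So there is $w_a\in\A$ with $\|w_a-p_a\|_{C^0}=O(\eps)$. With \eqref{eq:Qa}, we obtain uniformly on $\Tm^2$
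\[
w_a/Q_a=\kappa_a(x)c(x,y)+\kappa_a(y)c(y,x)+O(\eps),\qquad\kappa_a:=T_a/B_a .
\]
Lemma~\ref{lem:all} and the symmetry of $K$ now imply
\begin{equation}
\int_\Tm\kappa_a(x)K_j(x)\,\d x=O(\eps),\qquad K_j(x):=\int_\Tm K(x,y)\,\Theta(x,y)^j\,\d y,
\label{eq:moments}
\end{equation}
uniformly in $a\in\mathcal U$.

The kernels $\kappa_a$ form an approximate identity, up to a constant factor. Indeed, $\kappa_{r\xi}(x)=\kappa_r(\bar\xi x)$ for $\xi\in\Tm$, and $|\kappa_a|\le C|t_a|^2/\eps$, which is a multiple of the Poisson kernel at $a$. The residues of $\kappa_a(z)/z$ at $0$ and $a$ give
\[
\int_\Tm\kappa_a\,\d x=\frac{\eps^{J-1}}{\mathbf e(\eps)}+\frac1{|a|^2\,\mathbf e'(1)}\longrightarrow\frac1{\mathbf e'(1)}\ne0\qquad(\eps\to0).
\]
So the left side of \eqref{eq:moments}, with $a=r\xi$, converges in $L^1(\d\xi)$ to $K_j(\xi)/\mathbf e'(1)$ as $r\to1$. Hence $K_j=0$ for all $j\ge0$. This means that for almost every $x$, the function $K(x,\cdot)/\vartheta(x,\cdot)$ lies in the Hardy space $H^1$ of the variable $\Theta$.

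Finally, $\int|K(x,y)|\,\d x=W(y)$ by symmetry. So we can write $|K(x,y)|=W(y)L(x,y)$ with $0\le L\in L^1(\Tm^2)$. For almost every $x$,
\[
\int_\Tm\log|K(x,y)|\,\d y\le\int_\Tm\log W\,\d y+\int_\Tm L(x,y)\,\d y=-\infty .
\]
The modulus of a nonzero $H^1$ function has an integrable logarithm \cite[Ch.~2]{Dur}, and $\vartheta$ is bounded above and below. Therefore $K=0$.
\end{proof}

\section{Tensor tomography - Proof of Theorems \ref{thm:szego} and \ref{thm:sources}}\label{sec:linear}

\begin{proof}[Proof of Theorem \ref{thm:szego}]
Let $k=I_mf$. If $w$ is a first integral with no modes below $m+1$, Santal\'o's formula gives
\[
\int_\inward k\,w\,\mu\,\d\alpha\,\d s=\int_{SM}(\ell_mf)\,w\,\d\Sigma^3=0 .
\]
So $k$ is of holomorphic type. Also $k\circ\Sc_A=(-1)^mk$. If the logarithmic integral is $-\infty$, then $I_mf=0$ by Theorem~\ref{thm:main}.

It remains to see that $f$ is potential. For smooth $f$ this is \cite{PSU13}; for integrable $f$ we argue by duality. Let $u\in L^1(SM)$ be the integral of $\ell_mf$ along the flow from $\inward$. Since $I_mf=0$, the function $u$ vanishes at both ends of almost every geodesic. Hence $u(z,-v)=(-1)^{m-1}u(z,v)$, and
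\begin{equation}
\int_{SM}(\ell_mf)\,h\,\d\Sigma^3=-\int_{SM}u\,Xh\,\d\Sigma^3,\qquad h\in C^\infty(SM).
\label{eq:weak}
\end{equation}
Let $\psi\in C^\infty(SM)$ consist of a single mode $j\ge m$. Apply Lemma~\ref{lem:hif} to $\varpi^{-j-1}\psi$, and multiply the solution by $\varpi^{j+1}$. This gives $\psi=Xh$, where $h$ has no modes below $j+1$. By \eqref{eq:weak}, $\int u\psi\,\d\Sigma^3=0$, so $u_{-j}=0$. Using $\bar h$ in place of $h$ gives $u_j=0$. With the parity of $u$, we conclude that $u=\ell_{m-1}q$ for an integrable tensor $q$, or $u=0$ if $m=0$. Then \eqref{eq:weak} is \eqref{eq:potential}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sources}]
(a)$\implies$(b). The tensor $d^\gamma f$ is integrable. By Lemma~\ref{lem:weights}, $I_md^\gamma f=\mu^{2\gamma+1}F$, where $F$ is H\"older continuous with some exponent $\nu>0$. Since $F(x,\cdot)=0$ for $x\in E$, we get $\|I_md^\gamma f\|_x\le C\dist(x,E)^\nu$. Theorem~\ref{thm:szego} applies.

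(b)$\implies$(c) is immediate.

(c)$\implies$(a). Suppose that $E$ is a Beurling--Carleson set. By the smooth version \cite{TW} of Carleson's theorem \cite{Car}, some nonzero $\phi=\sum\phi_nz^n\in A^\infty$ vanishes on $E$.

For $p,q\ge0$, let $R_{p,q}$ be the Zernike polynomial of degree $p+q$ which equals $x^{p-q}$ on $\Tm$. It is bounded by $1$ on $\Dm$. Its integral over the chord from $x=e^{i(\omega-t)}$ to $y=e^{i(\omega+t)}$, $0<t<\pi$, is
\[
I_0R_{p,q}=\frac{2\sin((p+q+1)t)}{p+q+1}\,e^{i(p-q)\omega}=\frac{y^{p+1}\bar x^q-x^{p+1}\bar y^q}{(p+q+1)\,v},\qquad v:=\frac{y-x}{|y-x|}=ie^{i\omega}.
\]
This is Cormack's formula \cite{Cor}, the case $\gamma=0$ of the singular value decomposition used in \cite{KM}. Set
\[
f_0:=\sum_{p,q\ge0}(p+q+1)\,\phi_p\overline{\phi_q}\,R_{p,q},\qquad f:=f_0\,\d z^m .
\]
The coefficients decay rapidly, and $\|R_{p,q}\|_{C^k}\le C_k(p+q+1)^{2k}$ by Markov's inequality. So $f$ is smooth on $\Dm$, and
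\[
I_mf=v^{m-1}\Big(y\,\phi(y)\overline{\phi(x)}-x\,\phi(x)\overline{\phi(y)}\Big).
\]
This vanishes for $x\in E$. It does not vanish identically, because the two terms in the bracket have disjoint sets of frequencies in $y$. Thus $f$ is not potential, and (c) fails for every $m$. The real or the imaginary part of $f$ is a real example.
\end{proof}

\section{Nonlinear problems - Proof of Theorems \ref{thm:rigidity} and \ref{thm:nonabelian}}\label{sec:nonlinear}

Both nonlinear problems produce data of holomorphic type exactly, with no linearization.

\begin{lemma}\label{lem:jump}
If $h\in C^\infty(\partial SM)$ has no negative modes, then $k=h-h\circ\Sc$ is of holomorphic type.
\end{lemma}

\begin{proof}
Let $w$ be a first integral with no modes below $2$. We have $w=w\circ\Sc$, and $\Sc$ preserves $|\mu|\,\d\alpha\,\d s$. Hence
\[
\int_\inward k\,w\,\mu\,\d\alpha\,\d s=\int_{\partial SM}h\,w\cos\alpha\,\d\alpha\,\d s .
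\]
The last integrand has only positive modes in $\alpha$, so the integral vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
The coordinates $(x,\alpha)$ identify the boundaries of the two unit tangent bundles, together with their Fourier modes. For distinct $x,y\in\partial M$, let $\alpha_i(x,y)\in(-\pi/2,\pi/2)$ be the angle at $x$ of the $g_i$-geodesic from $x$ to $y$. Put $\Delta=r_{g_1}-r_{g_2}$ on $\partial M\times\partial M$. Derivatives are taken with respect to the common arclength. The first variation formula gives $\sin\alpha_i=\pm\partial_xr_{g_i}$, with a sign that depends only on the orientation. Hence
\begin{equation}
|\alpha_1(x,y)-\alpha_2(x,y)|+|\alpha_1(y,x)-\alpha_2(y,x)|\le C|\nabla\Delta(x,y)|^{1/2}.
\label{eq:angles}
\end{equation}

\emph{Step 1: a gradient bound.} Each $r_{g_i}^2$ is smooth, and near the diagonal it is the squared arclength difference times a smooth positive function. If we cut $\partial M$ at $y$, then $\phi=\Delta(\cdot,y)$ is therefore a smooth function on a closed interval. It vanishes at both ends, and its $C^2$ norm is bounded independently of $y$. For $\eps>0$, an integration by parts gives
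\[
\int\frac{(\phi')^2}{(|\phi|+\eps)^{1/2}}=-\int\phi''\int_0^\phi\frac{\d t}{(|t|+\eps)^{1/2}}\le2\int|\phi''|\,|\phi|^{1/2}\le C .
\]
The same holds in the other variable. Since $|\Delta(x,y)|\le\delta(x)$, we obtain
\begin{equation}
\iint\frac{|\nabla\Delta(x,y)|^2}{(\delta(x)+\eps)^{1/2}}\,\d s(y)\,\d s(x)\le C,
\label{eq:gradient}
\end{equation}
with $C$ independent of $\eps$.

\emph{Step 2: transfer of first integrals.} Let $\A_2$ be the algebra $\A$ of the metric $g_2$, and let $h$ be the boundary trace of an element of $\A_2$. Let $\Sc_1$ be the scattering relation of $g_1$. By Lemma~\ref{lem:jump}, $k=h-h\circ\Sc_1$ is of holomorphic type for $g_1$. Since $h$ is even, the value of $k$ on the $g_1$-geodesic from $x$ to $y$ is
\begin{equation}
h\big(x,\alpha_1(x,y)\big)-h\big(y,\alpha_1(y,x)\big).
\label{eq:mismatch}
\end{equation}
In particular, $k$ changes sign under reversal. The expression \eqref{eq:mismatch} vanishes when $\alpha_1$ is replaced by $\alpha_2$, so $|k|\le C|\nabla\Delta|^{1/2}$ by \eqref{eq:angles}. The derivative $\partial_y\alpha_1$ is bounded by Lemma~\ref{lem:chords}. H\"older's inequality then gives
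\[
\|k\|_x^4\le C\int_{\partial M}|\nabla\Delta(x,y)|^2\,\d s(y).
\]
Apply $\log t\le t$ to $t=\|k\|_x^4(\delta(x)+\eps)^{-1/2}$ and use \eqref{eq:gradient}. We find
\[
4\int_{\partial M}\log\|k\|_x\,\d s\le C+\frac12\int_{\partial M}\log(\delta+\eps)\,\d s .
\]
The right side tends to $-\infty$ as $\eps\to0$. By Theorem~\ref{thm:main}, $k=0$.

\emph{Step 3: conclusion.} Fix $x\ne y$. Let the $g_2$-geodesics issued from $(x,\alpha_1(x,y))$ and $(y,\alpha_1(y,x))$ end at $x'$ and $y'$, respectively. By Step 2, every element of $\A_2$ takes the same value on these two geodesics. Lemma~\ref{lem:separate} gives $\{x,x'\}=\{y,y'\}$, so $x'=y$. Thus $\alpha_1=\alpha_2$, and $\partial_x\Delta=0$ off the diagonal. Since $\Delta$ is continuous and vanishes on the diagonal, $\Delta=0$. By \cite{PU05}, two simple metrics with the same boundary distance function differ by a diffeomorphism fixing the boundary.

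The last assertion of the theorem follows because $\delta$ is Lipschitz, so that $\delta|_E=0$ implies $\delta\le C\dist(\cdot,E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonabelian}]
By the transport Oka--Grauert principle \cite{BP}, there are $F_i\in C^\infty(SM;GL(n,\Cm))$ with $XF_i+(\ell_1A_i+\Phi_i)F_i=0$, such that $F_i$ and $F_i^{-1}$ have no negative modes. Then $C_{A_i,\Phi_i}=F_i\,(F_i\circ\Sc)^{-1}$. The matrix $h=F_2^{-1}F_1$ has no negative modes, and on $\inward$,
\[
k:=h-h\circ\Sc=F_2^{-1}\big(C_{A_1,\Phi_1}-C_{A_2,\Phi_2}\big)(F_1\circ\Sc).
\]
The smooth functions $k$ and $k\circ\Sc_A$ vanish for $x\in E$, so they are $O(\dist(x,E))$. Lemma~\ref{lem:jump} and Theorem~\ref{thm:main}, applied to each entry, give $k=0$. Hence $C_{A_1,\Phi_1}=C_{A_2,\Phi_2}$ on all of $\inward$. On a simple surface, this implies the stated gauge equivalence \cite{PS}.
\end{proof}

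\appendix
\section{Regularity of singularly weighted data}\label{sec:weights}

The following factorization is well known for smooth integrands; see \cite{MM}.

\begin{lemma}\label{lem:weights}
Let $(M,g)$ be simple, $d$ a boundary defining function, $\gamma>-1$, and $f$ a H\"older continuous symmetric $m$-tensor. Then $I_md^\gamma f=\mu^{2\gamma+1}F$, where $F$ is H\"older continuous on $\inward$.
\end{lemma}

\begin{proof}
The function $\tau$ is smooth on $\inward$. Along a geodesic, $\phi(t)=d(\gamma_{x,\alpha}(t))$ vanishes at $0$ and $\tau$. Therefore
\[
\phi(u\tau)=\tau^2u(1-u)\,\rho(x,\alpha,u),\qquad0\le u\le1,
\]
where $-\rho$ is the second divided difference of $\phi$ at $0,u\tau,\tau$. The function $\rho$ is smooth. It is positive when $\tau>0$, because $d>0$ in the interior and the geodesic is transversal to the boundary. When $\tau=0$ it equals $-\phi''(0)/2$, which is positive by strict convexity. The identity $\tau\rho(x,\alpha,0)=\phi'(0)=|\nabla d(x)|\,\mu$ shows that $\tau/\mu$ is smooth and positive. Finally,
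\[
I_md^\gamma f=\tau^{2\gamma+1}\int_0^1u^\gamma(1-u)^\gamma\rho^\gamma\,\ell_mf(\varphi_{u\tau})\,\d u,
\]
and the last integral is H\"older continuous in $(x,\alpha)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR} Yu.~E. Anikonov and V.~G. Romanov, \emph{On uniqueness of determination of a form of first degree by its integrals along geodesics}, J. Inverse Ill-Posed Probl. \textbf{5} (1997).

\bibitem{Beu} A. Beurling, \emph{Ensembles exceptionnels}, Acta Math. \textbf{72} (1940), 1--13.

\bibitem{BP} J. Bohr and G.~P. Paternain, \emph{The transport Oka--Grauert principle for simple surfaces}, J. \'Ec. polytech. Math. \textbf{10} (2023), 727--769.

\bibitem{Car} L. Carleson, \emph{Sets of uniqueness for functions regular in the unit circle}, Acta Math. \textbf{87} (1952), 325--345.

\bibitem{Cor} A.~M. Cormack, \emph{Representation of a function by its line integrals, with some radiological applications. II}, J. Appl. Phys. \textbf{35} (1964), 2908--2913.

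\bibitem{Dur} P.~L. Duren, \emph{Theory of $H^p$ Spaces}, Academic Press, 1970.

\bibitem{HSSW} C. Hamaker, K.~T. Smith, D.~C. Solmon and S.~L. Wagner, \emph{The divergent beam X-ray transform}, Rocky Mountain J. Math. \textbf{10} (1980), 253--283.

\bibitem{KM} J. Kay and F. Monard, \emph{Singularly weighted X-ray tensor tomography}, arXiv preprint, November 2025.

\bibitem{KS} V.~P. Krishnan and P. Stefanov, \emph{A support theorem for the geodesic ray transform of symmetric tensor fields}, Inverse Probl. Imaging \textbf{3} (2009), 453--464.

\bibitem{MM} R. Mazzeo and F. Monard, \emph{Double b-fibrations and desingularization of the X-ray transform on manifolds with strictly convex boundary}, arXiv:2112.14904.

\bibitem{MMZ} R.~K. Mishra, F. Monard and Y. Zou, \emph{The $C^\infty$-isomorphism property for a class of singularly-weighted X-ray transforms}, arXiv:2203.09861.

\bibitem{PS} G.~P. Paternain and M. Salo, \emph{The non-Abelian X-ray transform on surfaces}, arXiv:2006.02257.

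\bibitem{PSU13} G.~P. Paternain, M. Salo and G. Uhlmann, \emph{Tensor tomography on surfaces}, Invent. Math. \textbf{193} (2013), 229--247.

\bibitem{PSU23} G.~P. Paternain, M. Salo and G. Uhlmann, \emph{Geometric Inverse Problems, with Emphasis on Two Dimensions}, Cambridge University Press, 2023.

\bibitem{PU04} L. Pestov and G. Uhlmann, \emph{On characterization of the range and inversion formulas for the geodesic X-ray transform}, Int. Math. Res. Not. (2004), no.~80, 4331--4347.

\bibitem{PU05} L. Pestov and G. Uhlmann, \emph{Two dimensional compact simple Riemannian manifolds are boundary distance rigid}, Ann. of Math. \textbf{161} (2005), 1093--1110.

\bibitem{SU11} M. Salo and G. Uhlmann, \emph{The attenuated ray transform on simple surfaces}, J. Differential Geom. \textbf{88} (2011), 161--187.

\bibitem{SSW} K.~T. Smith, D.~C. Solmon and S.~L. Wagner, \emph{Practical and mathematical aspects of the problem of reconstructing objects from radiographs}, Bull. Amer. Math. Soc. \textbf{83} (1977), 1227--1270.

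\bibitem{SUV} P. Stefanov, G. Uhlmann and A. Vasy, \emph{Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge}, Ann. of Math. \textbf{194} (2021), 1--95.

\bibitem{TW} B.~A. Taylor and D.~L. Williams, \emph{Ideals in rings of analytic functions with smooth boundary values}, Canad. J. Math. \textbf{22} (1970), 1266--1283.

\bibitem{UV} G. Uhlmann and A. Vasy, \emph{The inverse problem for the local geodesic ray transform}, Invent. Math. \textbf{205} (2016), 83--120.

\bibitem{Two} \emph{Tensor tomography from two local theorems}, preprint, arXiv:2612.35865.

\bibitem{Lens} \emph{Local and global lens rigidity and tensor tomography on Riemannian surfaces}, preprint, arXiv:2612.40316.

\end{thebibliography}

\end{document}
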